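\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cW}{\mathcal W}
\newcommand{\bu}{\mathbf u}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The 1D focusing NLS on the optimal time scale]{Attractive Bosons on the Optimal Time Scale:\\
The 1D Focusing Cubic NLS and Its Breakdown at $t\sim\sqrt N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

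\begin{abstract}
We study $N$ bosons on the line with an attractive contact interaction of strength $1/N$. The initial state is $\phi_0^{\otimes N}$, where $\phi_0$ is a generic Schwartz function which may contain any number of solitons together with radiation. The focusing cubic NLS is known to describe this system for times of order $\log N$. We determine the marginal densities in trace norm for $|t|\le N^{1/2+\ve}$. They are given by a mixture of NLS solutions whose soliton positions and phases carry Gaussian shifts of size $t/\sqrt N$, with an explicit covariance. If a soliton is present, propagation of chaos holds in this range if and only if $t=o(\sqrt N)$. At large multiples of $\sqrt N$, the condensate fraction approaches the mass of the radiation. The proof solves the inverse scattering problem for the $N$-body wave function itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

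A Bose--Einstein condensate with attractive interactions forms bright solitons when it is held in a narrow waveguide. Single solitons and soliton trains were observed in 2002 \cite{Khaykovich,Strecker}. Such experiments are interpreted through the focusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\phi=-\partial_x^2\phi-2|\phi|^2\phi,\qquad \phi(0)=\phi_0,\qquad \|\phi_0\|_{L^2}=1.
\end{equation}
The gas itself is modeled by the attractive Lieb--Liniger Hamiltonian
\begin{equation}\label{HN}
H_N=-\sum_{j=1}^N\partial_{x_j}^2-\frac2N\sum_{i<j}\delta(x_i-x_j),
\end{equation}
defined by its quadratic form on $H^1(\R^N)$. A dilation turns any other attractive mean-field coupling into this one, so the normalization is not a smallness condition. Let
\[
\gamma_N^{(k)}(t)=\Tr_{k+1,\dots,N}|\Psi(t)\ra\la\Psi(t)|,\qquad \Psi(t)=e^{-itH_N}\phi_0^{\otimes N},
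\]
be the marginal densities. To derive \eqref{NLS} is to prove the propagation of chaos
\begin{equation}\label{chaos}
\lim_{N\to\infty}\Tr\big|\gamma_N^{(k)}(t)-|\phi(t)\ra\la\phi(t)|^{\otimes k}\big|=0 .
\end{equation}

For fixed $t$ this is well understood. After the defocusing work of Adami, Golse and Teta \cite{AGT}, X.~Chen and Holmer \cite{CH} proved \eqref{chaos} for attractive interactions $N^{\beta-1}V(N^\beta x)$ with $0<\beta<1$. Nam and Napi\'orkowski \cite{NN} obtained a norm approximation for all $\beta>0$. The contact interaction was treated by Ammari and Breteaux \cite{AB}, and with a rate and for both signs by Rosenzweig \cite{Ros}. These proofs rest on compactness or on Gr\"onwall's inequality. The error in \cite{Ros}, for example, is $O(N^{-1/6}e^{C|t|})$, which restricts the time to $|t|\lesssim\log N$. Better time dependence is known in three dimensions when the condensate disperses \cite{GM} or is homogeneous \cite{BBM}. A solution of \eqref{NLS} made of solitons and radiation does neither.

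One does not expect \eqref{chaos} to last forever. Linearized quantum theory \cite{HL} predicts that the mass and velocity of a soliton fluctuate by $N^{-1/2}$, so that its phase and position become uncertain at $t\sim\sqrt N$. Bethe ansatz computations for small $N$ \cite{Yur} and a Bogoliubov calculation \cite{Mar} predict further that these fluctuations split bound states of solitons, which \eqref{NLS} forbids. This leads to the following question.

\begin{problem}
For general data, find the time scale on which \eqref{chaos} holds, and describe the gas once it fails.
\end{problem}

We give the answer in terms of scattering data. For a Schwartz function $u$ and $\im z\ge0$, consider the Zakharov--Shabat system
\begin{equation}\label{ZS}
\psi_1'=-\bar u\psi_2,\qquad \psi_2'=iz\psi_2+u\psi_1 .
\end{equation}
It has solutions $f(x,z)$ and $e^{izx}g(x,z)$ with $f(-\infty,z)=(1,0)^T$ and $g(+\infty,z)=(0,1)^T$. Put
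\[
a(z)=f_1g_2-f_2g_1,\qquad b(k)=\int e^{-ikx}u(x)f_1(x,k)\,dx\quad(k\in\R).
\]
We call $u$ \emph{generic} if $a$ has no real zero and its zeros $z_1,\dots,z_n$ in the upper half-plane are simple. This is an open and dense condition \cite{BC}. Write $\kappa_j=\im z_j$ and $a_j'=a'(z_j)$. The norming constants $c_j\neq0$ are defined by $f(x,z_j)=c_je^{iz_jx}g(x,z_j)$.

We use the following classical facts \cite[Part I, Chapters I--III]{FT}. The data $(a,b,c_j)$ determine $u$. Replacing the $c_j$ by arbitrary nonzero numbers gives the data of another Schwartz function. Under \eqref{NLS}, $a$ is constant, $b$ is multiplied by $e^{-ik^2t}$, and $c_j$ is multiplied by $e^{-iz_j^2t}$. Finally,
\begin{equation}\label{mass}
\|u\|_{L^2}^2=2\sum_j\kappa_j-\frac1{2\pi}\int\log(1-|b|^2)\,dk .
\end{equation}
The $j$-th soliton has mass $2\kappa_j$, velocity $2\re z_j$, phase parameter $\arg c_j$ and position parameter $\mathsf x_j=\kappa_j^{-1}\log|c_j|$.

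Let $\phi_0$ be generic. For $\omega\in\C^n$, let $\phi^\omega$ be the NLS solution obtained from $\phi$ by multiplying each $c_j$ by $e^{\omega_j}$. Let $\xi$ be the centered Gaussian vector in $\C^n=\R^{2n}$ such that, for $\theta\in\C^n$,
\begin{equation}\label{cov}
\begin{gathered}
\E\Big(\re\sum_j\bar\theta_j\xi_j\Big)^2=\|r_\theta\|_{L^2}^2-|\la\phi_0,r_\theta\ra|^2,\\
r_\theta=\frac12\sum_j\Big(\bar\theta_j\frac{f_2g_2}{a_j'}+\theta_j\overline{\Big(\frac{f_1g_1}{a_j'}\Big)}\Big)(\cdot,z_j).
\end{gathered}
\end{equation}
Here $f$ and $g$ are computed for $\phi_0$, and $r_\theta$ is the $\bar u$-gradient of $\re\sum\bar\theta_jz_j$ at $\phi_0$.

\begin{theorem}[Main Theorem]\label{T:main}
Let $\phi_0$ be a normalized generic Schwartz function with $n\ge0$ solitons. There is $\ve_0>0$, depending only on $n$, such that for every $k\ge1$, all $N\geq k$ and all $|t|\le N^{1/2+\ve_0}$,
\[
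\Tr\Big|\gamma_N^{(k)}(t)-\E\,|\phi^{\omega}(t)\ra\la\phi^{\omega}(t)|^{\otimes k}\Big|\le C(\phi_0,k)N^{-\ve_0},
\qquad \omega_j=\frac{2\kappa_jt}{\sqrt N}\,\xi_j .
\]
\end{theorem}

For $n=0$ the theorem gives \eqref{chaos} on the whole time interval. For $n\geq1$ it identifies the exact threshold.

\begin{theorem}[Optimality]\label{T:opt}
Assume in addition that $n\ge1$.

(a) For $|t|\le N^{1/2+\ve_0}$,
\begin{align*}
C^{-1}\min\Big(1,\frac{t^2}N\Big)-CN^{-\ve_0}&\le1-\|\gamma_N^{(1)}(t)\|_{\rm op}\\
&\le1-\la\phi(t),\gamma_N^{(1)}(t)\phi(t)\ra\le C\frac{t^2}N+CN^{-\ve_0}.
\end{align*}
Thus, along a sequence of times $t_N$ in this range, \eqref{chaos} holds if $t_N=o(\sqrt N)$. Otherwise it fails, and it still fails if $\phi(t_N)$ is replaced by any other sequence of one-particle states.

(b) The condensate fraction which survives is the mass of the radiation:
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\Big|\|\gamma_N^{(1)}(T\sqrt N)\|_{\rm op}-\Big(1-2\sum_j\kappa_j\Big)\Big|=0 .
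\]
\end{theorem}

For example, $\phi_0=\frac14\operatorname{sech}(x/8)$ has $b=0$, $z_1=i/8$ and $z_2=3i/8$ \cite{SY}. The solution is a breather, and $|\phi|$ is periodic in time. In Theorem \ref{T:main} the relative position of its two solitons is shifted by $2t\re(\xi_1-\xi_2)/\sqrt N$. This has positive variance for $t\ne0$, since $\re z_1$ can be varied alone, at fixed mass, within the explicit two-soliton family. We thereby prove the dissociation predicted in \cite{Yur,Mar}, for factorized data.

\begin{corollary}\label{C:smooth}
Both theorems remain true, with a smaller $\ve_0=\ve_0(n,\beta)$, if $-2\delta(x)$ in \eqref{HN} is replaced by $N^\beta V(N^\beta x)$, where $V$ is even and Schwartz, $\int V=-2$, and $\beta>3$.
\end{corollary}

The proof depends on integrability. It does not cover a trap, the range $\beta<1$ of \cite{CH}, or data which are only asymptotically factorized. We have not tried to optimize $\ve_0$.

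The algebraic objects that we use are known. An exchange operator of Dunkl type which commutes with \eqref{HN} goes back to Polychronakos \cite{Poly} and Murakami and Wadati \cite{MW}; see also \cite{EOS}. Wick ordered Jost functions come from the quantum inverse scattering method of Sklyanin \cite{Skl}, and Vlaar \cite{Vla} relates the two constructions. Creamer, Thacker and Wilkinson \cite{CTW} formulated an operator Gel'fand--Levitan equation for the repulsive gas. Our contribution is a stability theory for the $N$-body inverse problem. We use the Dunkl operator as a Lax operator and show that its wave operators are nearly triangular. The solitons leave a defect of finite rank, which we control by an adiabatic invariant. No Gr\"onwall argument is used.

\subsection{Organization of the Paper}
In \S\ref{S:scat} we put the classical inverse problem in the form we need. In \S\ref{S:main} we prove Theorem \ref{T:main} from three estimates. The one for the radiation is proved in \S\ref{S:lax}, and the two for the solitons in \S\ref{S:sol}. Theorem \ref{T:opt} is proved in \S\ref{S:opt}. Appendix \ref{A:wick} contains the facts on Wick quantization, and Appendix \ref{A:smooth} proves Corollary \ref{C:smooth}.

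\section{Scattering Transform}\label{S:scat}

This section is a version of the Gel'fand--Levitan--Marchenko theory. We give proofs because the constants must be independent of time and of the norming constants.

Inner products are antilinear on the left, and unlabeled norms are $L^2$ or operator norms. We write $\hat h(k)=\int e^{-ikx}h$ and $\tau_sh=h(\cdot-s)$. The operators $\chi_\Delta$, $\chi_{>y}$, $\chi_{<y}$ multiply by indicator functions of the first variable.

Let $u$ be generic with $\|u\|\le1$. Solutions of \eqref{ZS} satisfy
\begin{equation}\label{diss}
(|\psi|^2)'=-2\im z\,|\psi_2|^2,
\end{equation}
which gives $|f|,|g|\le1$. We use the scalar Lax operator (see \cite{KSS})
\[
Lh=h'+u\int_{-\infty}^x\bar uh,\qquad L^*h=-h'+u\int_x^\infty\bar uh,\qquad L+L^*=|u\ra\la u|.
\]
Both $e^{-sL}$ and $e^{-sL^*}$ are contractions for $s\ge0$. By \eqref{ZS},
\[
(L-iz)f_2=u,\qquad (L^*+i\bar z)\bar g_1=u,\qquad a(z)=1-\la u,(L-iz)^{-1}u\ra .
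\]
Hence $m_j^+=f_2(\cdot,z_j)$ and $m_j^-=\overline{g_1(\cdot,z_j)}$ satisfy
\begin{equation}\label{eig}
\begin{gathered}
\la u,m_j^\pm\ra=1,\qquad L^*m_j^+=-iz_jm_j^+,\qquad Lm_j^-=i\bar z_jm_j^-,\\
\|m_j^\pm\|^2=(2\kappa_j)^{-1},\qquad\la m_j^-,m_l^+\ra=ia_j'\delta_{jl}.
\end{gathered}
\end{equation}
The reflection $x\mapsto-x$ exchanges $L$ with $L^*$ and $(f_1,f_2)$ with $(\bar g_2,\bar g_1)$. It replaces $z$, $c_j$, $b(k)$ by $-\bar z$, $1/\bar c_j$, $b(-k)$. Every statement below therefore has a mirror image.

\begin{definition}
A bounded operator $W$ on scalar or vector-valued $L^2(\R)$ is \emph{Volterra} if $\chi_{>y}W=\chi_{>y}W\chi_{>y}$ for all $y$, and $\|\chi_\Delta(W-1)\chi_\Delta\|\le e^{|\Delta|}-1$ for all bounded intervals $\Delta$.
\end{definition}

A Volterra operator extends to functions which are $L^2$ on every right half-line. It is injective on functions supported in a left half-line, as one sees by moving left in steps of length $1/2$.

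Iteration of \eqref{ZS} gives
\begin{equation}\label{series}
g_2(x,z)=\sum_{r\ge0}(-1)^r\int_{x<y_1<y_1'<\dots<y_r<y_r'}e^{izd}\prod_{i=1}^ru(y_i)\bar u(y_i'),\qquad d=\sum_i(y_i'-y_i).
\end{equation}

\begin{definition}
We define $W_+h(x)$ by \eqref{series} with $h(x+d)$ in place of $e^{izd}$. The operator $W_-$ is its mirror image.
\end{definition}

\begin{lemma}\label{L:W}
The operators $W_+$ and $W_-^*$ are Volterra contractions. They are the strong limits of $e^{-sL^*}\tau_s$ and $\tau_se^{-sL^*}$ as $s\to\infty$. Moreover,
\begin{gather*}
e^{-sL^*}W_+=W_+\tau_{-s},\qquad W_-^*e^{-sL^*}=\tau_{-s}W_-^*,\qquad W_-^*W_+=a(-i\partial),\\
W_+(c_je^{iz_jx})=m_j^+,\qquad W_\mp^*m_j^\pm=0,\qquad\widehat{W_\pm^*u}=b,
\end{gather*}
and
\begin{equation}\label{cook}
\|(W_+-1)\chi_{>y}\|\le\int_0^\infty\|\chi_{>y+s}u\|\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The $r$-th term of the Dyson series of $e^{-sL^*}\tau_s$ is the $r$-th term of $W_+$ with the extra constraint $y_r'<x+s+d$. By Minkowski's inequality its norm is at most $\|u\|_{L^1}^{2r}/(2r)!$, uniformly in $s$. Dominated convergence gives both strong limits, and hence the intertwining relations. It also gives $W_-^*W_+=\lim\tau_sW_+\tau_{-s}=a(-i\partial)$, because $a=g_2(-\infty,\cdot)$.

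Compression to $\Delta$ forces $d<|\Delta|$. Since $\int|u(y)u(y+d_i)|dy\le1$, the compressed $r$-th term has norm at most $|\Delta|^r/r!$. So both operators are Volterra.

By definition $W_+e^{izx}=e^{izx}g_2$, which gives the formula for $m_j^+$. The identity $W_\mp^*m_j^\pm=0$ follows from \eqref{eig}. For real $k$,
\[
\int\bar ue^{ikx}g_2\,dx=\lim_{x\to-\infty}e^{ikx}g_1=\bar b(k),
\]
because the $\C^2$ inner product of $f$ and $e^{ikx}g$ is constant. Thus $\widehat{W_+^*u}=b$, and reflection gives $\widehat{W_-^*u}=b$. Differentiating $e^{-sL^*}\tau_s\chi_{>y}$ in $s$ gives \eqref{cook}.
\end{proof}

\begin{lemma}\label{L:dec}
Every $h\in L^2$ has a unique decomposition $h=W_+p+\sum_j\lambda_jm_j^+$ with $p\in L^2$. It is given by
\[
p=a(-i\partial)^{-1}W_-^*h,\qquad \lambda_j=\frac{\la m_j^-,h\ra}{ia_j'},
\]
and $\|p\|_{H^\theta}\lesssim\|h\|_{H^\theta}$ for $0\le\theta\le1$. If $h$ is supported in $(-\infty,y]$, then so is
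\[
q=p+\sum_j\lambda_jc_je^{iz_jx},
\]
and
\begin{equation}\label{lambda}
W_+q=h,\qquad|\lambda_j|\lesssim\frac{\|h\|}{1+|c_je^{iz_jy}|}.
\end{equation}
The constants depend only on the function $a$.
\end{lemma}

\begin{proof}
Uniqueness and the formulas follow from Lemma \ref{L:W} and \eqref{eig}. The Sobolev bound follows from $W_-^*L^*=-\partial W_-^*$ and interpolation.

By density it suffices to prove existence when $h$ is supported in $(-\infty,y]$. Define $p$ by the formula. We have $1/a-1\in H^1(\R)$. Write $1/a(k)=1+\int K(d)e^{ikd}\,dd$. For $d<0$ the residue theorem gives $K(d)=i\sum_je^{-iz_jd}/a_j'$. Since $W_-^*h$ vanishes for $x>y$, the function $p$ is a combination of the $e^{iz_jx}$ there. Choose the $\lambda_j$ so that $q=0$ for $x>y$. Then $W_+q=W_+p+\sum\lambda_jm_j^+$ belongs to $L^2$ and is supported in $(-\infty,y]$. Also $W_-^*(W_+q-h)=0$. Since $W_-^*$ is Volterra, $W_+q=h$.

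The bound on $\lambda_j$ follows from \eqref{eig} and $|m_j^-(x)|\le|c_je^{iz_jx}|^{-1}$.
\end{proof}

\begin{lemma}\label{L:U}
Let $u^0$ and $u$ have the same function $a$, and let $b=e^{-ik^2t}b^0$. The norming constants are arbitrary. Then
\[
U\Big(W_+^0p+\sum\lambda_jm_j^{+,0}\Big)=W_+e^{it\partial^2}p+\sum\lambda_jm_j^+
\]
defines a unitary operator with $Uu^0=u$ and $UL^0=LU$. The mirror image of this formula defines the same operator.
\end{lemma}

\begin{proof}
For $h=W_+p+\sum\lambda_jm_j^+$, the identity $L+L^*=|u\ra\la u|$ and Lemma \ref{L:W} give
\begin{gather*}
\|h\|^2=\int_0^\infty|\la u,e^{-sL^*}h\ra|^2ds+\|a(-i\partial)p\|^2,\\
\la u,e^{-sL^*}h\ra=\frac1{2\pi}\int\bar b\,\hat p\,e^{iks}dk+\sum\lambda_je^{iz_js}.
\end{gather*}
Thus $U$ is unitary and $U^*u=u^0$. It intertwines the semigroups, and hence $L^0$ with $L$. Therefore $Um_j^{-,0}=m_j^-$. Finally $W_-^*U=e^{it\partial^2}(W_-^0)^*$, that is, $UW_-^0=W_-e^{it\partial^2}$.
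\end{proof}

From now on the superscript $0$ refers to $\phi_0$, constants may depend on $\phi_0$, and $N$ is large.

\begin{lemma}\label{L:tails}
Let $u=\phi^\omega(t)$ with $|t|+|\omega|\le N^{2/3}$, and let $R=N^{3/4}$. Then $\|u\|_{H^1}\lesssim1$, and $\|\chi_{|x|>r}u\|\lesssim r^{-3}$ for $r\ge R$. If $h$ is supported in $[-R,R]$, then $p$ in Lemma \ref{L:dec} satisfies $\|\chi_{<-r}p\|\lesssim r^{-1/2}\|h\|$ for $2R\le r\le N$.
\end{lemma}

\begin{proof}
The first bound follows from $\|Lu\|=\|L^0\phi_0\|$. By Lemmas \ref{L:W} and \ref{L:dec},
\[
u=W_+\Big(e^{it\partial^2}p_*+\sum_j\frac{c_je^{iz_jx}}{ia_j'}\Big),\qquad\hat p_*=b^0/a .
\]
The function $p_*$ is a fixed Schwartz function, and $|t|+|\mathsf x_j|\lesssim r^{8/9}$. So the function in parentheses has norm $O(r^{-3})$ on $(r,\infty)$. Since $W_+$ is a Volterra contraction, so does $u$. The left tail is the mirror image.

If $h$ is supported in $[-R,R]$, the mirror image of \eqref{cook} now gives $\|\chi_{<-R}W_-^*h\|\lesssim R^{-2}\|h\|$. The last claim follows because $1/a-1\in H^1$ implies $\int_{|d|>r}|K|\lesssim r^{-1/2}$.
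\end{proof}

\section{Proof of the Main Theorem (Theorem \ref{T:main})}\label{S:main}

Put $\hbar=1/N$ and $\hh_\nu=L^2_{\rm sym}(\R^\nu)$. Let $H_\nu$ be the Hamiltonian of $\nu$ particles with the pair interaction $-2\hbar\delta$, where $\nu-N$ stays bounded. The annihilation operator is
\[
\bu(x)\Phi=(\hbar\nu)^{1/2}\Phi(x,\cdot),\qquad\Phi\in\hh_\nu .
\]
A power series $G$ in $u,\bar u$ has a Wick quantization $\Op(G)$, obtained by substituting $\bu,\bu^*$ and placing every $\bu^*$ on the left. Appendix \ref{A:wick} defines a norm $|G|$ for which
\begin{equation}\label{prod}
\|\Op(G)\|\lesssim|G|,\qquad\|\Op(F)\Op(G)-\Op(FG)\|\lesssim\hbar|F||G|.
\end{equation}
It also shows that $f$, $g$ and $a$, regarded as functions of $u$, are bounded in this norm when $\im z>0$. We write $A(z)=\Op(a(z))$. The numbers $z_j$ and $a_j'$ remain those of $\phi_0$.

Let $\ve>0$ be small in terms of $n$. In exponents, $C$ depends only on $n$. We fix
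\[
|t|\le N^{1/2+\ve},\qquad\sigma=N^{-1/2-2\ve},\qquad R=N^{3/4},\qquad s=N^{15/16}.
\]
We single out the first particle by working in $\mathcal K=L^2(\R;\hh_{N-1})$, and we set
\[
Ih=h\otimes\phi_0^{\otimes(N-1)},\qquad\Psi=e^{-itH_N}\phi_0^{\otimes N},\qquad\Psi'=e^{-itH_{N-1}}\phi_0^{\otimes(N-1)}.
\]
The proof has five steps.

\medskip\noindent\textbf{Step I} (Radiation). We first find the $N$-body counterparts of $W_+$ and $m_j^+$.

\begin{theorem}\label{T:rad}
There is a Volterra operator $\cW$ on $\mathcal K$ such that, for $p\in H^{1/4}$ and $y\ge-R$,
\begin{gather}
\begin{split}
&\big\|e^{-itH_N}IW_+^0e^{-it\partial^2}p-\cW(p\otimes\Psi')\big\|\\
&\qquad\qquad\lesssim N^{-1/128}\|p\|_{H^{1/4}}+\|\chi_{<-s/4}p\|,
\end{split}\label{rad1}\\
\big\|e^{-itH_N}Im_j^{+,0}-\Op(f_2(\cdot,z_j))\Psi\big\|\lesssim N^{-1/2},\label{rad2}\\
\big\|\chi_{>y}\big(\cW(e^{iz_jx}\otimes\Psi')-e^{iz_jx}\Op(g_2(x,z_j))\Psi'\big)\big\|\lesssim N^{-1/3}e^{-\kappa_jy}.\label{rad3}
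\end{gather}
\end{theorem}

\medskip\noindent\textbf{Step II} (Measurement of the eigenvalues). Define self-adjoint operators by $Y_{2j-1}+iY_{2j}=-A(z_j)/a_j'$. They represent the deviations of the eigenvalues from $z_j$. We measure them with precision $\sigma\ll1/|t|$. Fix a real even $\eta\in C_c^\infty(-1,1)$ with $\int\eta^2=1$. For $\alpha'\in\C^n$ with real coordinates $\alpha'_{(1)},\dots,\alpha'_{(2n)}$, put
\[
\Pi_{\alpha'}=\prod_{l=1}^{2n}\eta\Big(\frac{Y_l-\alpha'_{(l)}}\sigma\Big),\qquad
\eta_\sigma(\alpha')=\prod_{l=1}^{2n}\eta\Big(\frac{\alpha'_{(l)}}\sigma\Big)^2,\qquad
\rho(\alpha')^2=\E\,\eta_\sigma\Big(\frac\xi{\sqrt N}-\alpha'\Big).
\]
The factors of $\Pi_{\alpha'}$ are ordered from left to right. With $d\mathfrak m=\sigma^{-2n}d\alpha'$, successive integration gives $\int\Pi_{\alpha'}^*\Pi_{\alpha'}d\mathfrak m=1$. If $n=0$, then $\Pi=\rho=1$ and there is no integration. We call a pair $(\alpha,\alpha')$ \emph{admissible} if $|\alpha|\le N^{-1/2+\ve}$ and $|\alpha-\alpha'|\le2n\sigma$.

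\begin{theorem}\label{T:meas}
The operator $\Pi_{\alpha'}$ commutes with $e^{-itH_\nu}$, and
\begin{equation}\label{comm}
\|[\Pi_{\alpha'},\Op(G)]\|\lesssim N^{-1/2+2\ve}|G|.
\end{equation}
Let $\Phi=\Pi_{\alpha'}\phi_0^{\otimes\nu}$ with $\nu\in\{N-1,N\}$. Then
\begin{equation}\label{clt}
\|\Phi\|^2=\rho(\alpha')^2+O(N^{-1/2+C\ve}).
\end{equation}
If $(\alpha,\alpha')$ is admissible and $\zeta=z_j+\alpha_j$, then
\begin{equation}\label{sharp}
\|A(\zeta)\Phi\|\lesssim\sigma\|\Phi\|+N^{-1+C\ve},\qquad\|(A'(\zeta)-a_j')\Phi\|\lesssim N^{-1/2+C\ve}.
\end{equation}
\end{theorem}

\medskip\noindent\textbf{Step III} (Norming constants). Fix an admissible pair, and write $\Pi=\Pi_{\alpha'}$ and $\rho=\rho(\alpha')$. Set
\[
\varphi=\varphi_\alpha=\phi^\omega(t),\qquad\omega_j=2\kappa_jt\alpha_j,
\]
and let $c_j$, $W_+$, $m_j^+$ refer to $\varphi$. After the measurement, the gas has the norming constants of $\varphi$ in the following sense. On $\mathcal K$, the operator $\Pi$ acts in $\hh_{N-1}$.

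\begin{theorem}\label{T:sol}
Let $Z_j(x)=\Op(f_2(x,z_j))\Psi-c_je^{iz_jx}\Op(g_2(x,z_j))\Psi'$. For $|y|\le R$,
\[
\|\chi_{(y,R)}\Pi Z_j\|\lesssim(1+|c_je^{iz_jy}|)\big(N^{-\ve/2}\rho+N^{-1/9}\big).
\]
\end{theorem}

\medskip\noindent\textbf{Step IV} (The inverse problem). Let $U$ be the unitary of Lemma \ref{L:U} which takes $\phi_0$ to $\varphi$. Define a bounded operator $E:L^2(\R)\to\mathcal K$ by
\[
Eh=\chi_{(-R,R)}\Pi\big(e^{-itH_N}IU^*h-h\otimes\Psi'\big).
\]
We need to estimate $E\varphi=\chi_{(-R,R)}\Pi(\Psi-\varphi\otimes\Psi')$. We do so by showing that $E$ is almost strictly triangular in both directions.

Divide $[-R,R]$ into $2^M$ equal cells of length $\ell\sim N^{-1/64}$, so that $M\lesssim\log N$. A step function will mean a function which is constant on each cell and vanishes outside $[-R,R]$. Let $\Delta=(y,y+\ell)$ be a cell. We claim that every step function $h$ supported in $[-R,y+\ell]$ satisfies
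\begin{equation}\label{corner}
\|\chi_{>y}Eh\|\lesssim\mathfrak e\|h\|,\qquad\mathfrak e=N^{-\ve/2}\rho+N^{-1/256}.
\end{equation}

Let $\|h\|=1$, and take $p,\lambda_j,q$ from Lemma \ref{L:dec}. Then $U^*h=W_+^0e^{-it\partial^2}p+\sum\lambda_jm_j^{+,0}$. Since $h$ is a step function, $\|p\|_{H^{1/4}}\lesssim\|h\|_{H^{1/4}}\lesssim\ell^{-1/4}$. By Lemma \ref{L:tails}, $\|\chi_{<-s/4}p\|\lesssim s^{-1/2}$. Using first \eqref{rad1} and \eqref{rad2}, and then \eqref{rad3} and \eqref{lambda}, we obtain
\begin{align*}
\chi_{>y}e^{-itH_N}IU^*h&=\chi_{>y}\Big(\cW(p\otimes\Psi')+\sum\lambda_j\Op(f_2(\cdot,z_j))\Psi\Big)+O(N^{-1/256})\\
&=\chi_{>y}\Big(\cW(q\otimes\Psi')+\sum\lambda_jZ_j\Big)+O(N^{-1/256}).
\end{align*}
Now $q$ vanishes for $x>y+\ell$, and both $W_+$ and $\cW$ are Volterra. From $\chi_\Delta h=\chi_\Delta W_+\chi_\Delta q$ we get $\|\chi_\Delta(q-h)\|\lesssim\ell$. Hence
\[
\chi_{>y}\cW(q\otimes\Psi')=\chi_\Delta\cW\chi_\Delta(q\otimes\Psi')=\chi_{>y}h\otimes\Psi'+O(\ell).
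\]
Theorem \ref{T:sol} and \eqref{lambda} bound the terms $\lambda_j\chi_{(y,R)}\Pi Z_j$. This proves \eqref{corner}.

Reflection sends $\alpha,\alpha'$ to $-\bar\alpha,-\bar\alpha'$. It preserves $\Pi$ because $\eta$ is even, and it preserves $U$ by Lemma \ref{L:U}. So the mirror image of \eqref{corner} holds for the same operator $E$.

We combine the two by the dyadic argument for triangular truncation \cite{KP}. Let $J$ run through the dyadic subintervals of $[-R,R]$ which are longer than a cell, and let $J_\pm$ be the halves of $J$. For any step function $h$,
\[
Eh=\sum_\Delta\chi_\Delta E\chi_\Delta h+\sum_J\big(\chi_{J_+}E\chi_{J_-}h+\chi_{J_-}E\chi_{J_+}h\big).
\]
The terms of each generation have disjoint inputs and disjoint outputs. Therefore $\|Eh\|\lesssim M\mathfrak e\|h\|$. By Lemma \ref{L:tails}, $\varphi$ is within $O(\ell)$ of a step function, so $\|E\varphi\|\lesssim\mathfrak e\log N$. Take the inner product with $\varphi$ in the first variable and use \eqref{comm}. With $\bu(\varphi)=\int\bar\varphi(x)\bu(x)dx$, we conclude that
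\begin{equation}\label{cond}
\|\bu(\varphi)\Pi\Psi-\Pi\Psi'\|\lesssim\mathfrak e\log N .
\end{equation}

\medskip\noindent\textbf{Step V} (Conclusion). Let $\gamma_{\alpha'}^{(k)}$ be the marginals of the unnormalized vector $\Phi=\Pi_{\alpha'}\Psi$. By \eqref{clt} and \eqref{cond},
\[
d:=\|\Phi\|^2-\|\bu(\varphi_\alpha)\Phi\|^2\lesssim\big(N^{-\ve/2}\rho^2+N^{-1/256}\big)\log N .
\]
Projecting the first $k$ variables of $\Phi$ onto $\varphi_\alpha$ changes $\Phi$ by at most $(kd)^{1/2}$ in norm. Thus, for every admissible pair,
\begin{equation}\label{piece}
\Tr\big|\gamma_{\alpha'}^{(k)}-\rho(\alpha')^2|\varphi_\alpha\ra\la\varphi_\alpha|^{\otimes k}\big|\lesssim_kN^{-\ve/5}\rho(\alpha')^2+N^{-1/600}.
\end{equation}
Let $\mathcal B=\{|\alpha'|\le\frac12N^{-1/2+\ve}\}$. Then $\mathfrak m(\mathcal B)\lesssim N^{6n\ve}$, and the Gaussian tail bound gives $\int_{\mathcal B}\rho^2d\mathfrak m=1-O(N^{-1})$. For $\alpha'\in\mathcal B$, average \eqref{piece} over $\alpha=\xi/\sqrt N$ with the probability weight $\eta_\sigma(\alpha-\alpha')/\rho(\alpha')^2$. If $\rho(\alpha')=0$, take $\alpha=\alpha'$ instead. Integration over $\mathcal B$ gives
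\[
\Tr\Big|\int_{\mathcal B}\gamma_{\alpha'}^{(k)}d\mathfrak m-\E\,|\varphi_{\xi/\sqrt N}\ra\la\varphi_{\xi/\sqrt N}|^{\otimes k}\Big|\lesssim_kN^{-\ve/5}+N^{-1/600+6n\ve}.
\]

It remains to see that the measurement has not changed the marginals. For an operator $O$ on $\hh_k$ of norm one, let $\mathbf O=\Op(\la u^{\otimes k},Ou^{\otimes k}\ra)$. Its expectation in any vector of $\hh_N$ is $1+O_k(\hbar)$ times the trace of $O$ against the $k$-th marginal. We have
\[
\la\Psi,\mathbf O\Psi\ra=\int\la\Pi_{\alpha'}\Psi,\Pi_{\alpha'}\mathbf O\Psi\ra\,d\mathfrak m
=\int_{\mathcal B}\la\Pi_{\alpha'}\Psi,\mathbf O\Pi_{\alpha'}\Psi\ra\,d\mathfrak m+O_k(N^{-1/4+C\ve}).
\]
On $\mathcal B$ we used \eqref{comm}. On its complement we used Cauchy--Schwarz and $\int_{\mathcal B^c}\|\Pi_{\alpha'}\Psi\|^2d\mathfrak m\lesssim N^{-1/2+C\ve}$, which follows by integrating \eqref{clt} over $\mathcal B$. For small $\ve$, Theorem \ref{T:main} follows with $\ve_0=\ve/5$. \qed

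\section{A Lax Operator for the $N$-body Hamiltonian}\label{S:lax}

Let $P_{1j}$ exchange $x_1$ and $x_j$. On $L^2(\R^\nu)$, with no symmetry imposed, define the Dunkl operator
\[
D=\partial_1+\hbar\sum_{j=2}^\nu B_j,\qquad B_j=\mathbf 1_{x_1>x_j}P_{1j}.
\]
It is a bounded perturbation of $\partial_1$. On $L^2(\R;\hh_{\nu-1})$ we have
\begin{equation}\label{DD}
D+D^*=\hbar\nu S-\hbar,
\end{equation}
where $S$ is the orthogonal projection onto $\hh_\nu$. Hence $\|e^{-s'D}\|\le e^{\hbar s'/2}$ for $s'\ge0$. The following commutation is known algebraically \cite{Poly,MW,EOS}. We need it for the closed operators.

\begin{theorem}\label{T:dunkl}
The operator $D$ commutes with $e^{-itH_\nu}$.
\end{theorem}

The proof is in \S\ref{S:dunkl}. We first record the consequences.

\begin{corollary}\label{C:dunkl}
For $\Phi\in\hh_\nu$ and $\im z>\hbar/2$,
\begin{equation}\label{res}
\Op(f_2(\cdot,z))\Phi=(\hbar\nu)^{1/2}(D-iz)^{-1}\Phi,\qquad A(z)\Phi=\Phi-\hbar\nu S(D-iz)^{-1}\Phi .
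\end{equation}
In particular, $A(z)$ commutes with $e^{-itH_\nu}$. For $\Phi$ in the domain of $D$ we have $\|\partial_1e^{-itH_\nu}\Phi\|\le\|\partial_1\Phi\|+C\|\Phi\|$. Consequently,
\begin{equation}\label{virial}
\|\partial_1\Psi'(t)\|\lesssim1,\qquad\|x_1\Psi'(t)\|\lesssim1+|t|.
\end{equation}
\end{corollary}

\begin{proof}
The range of $B_j$ consists of functions supported in $\{x_1>x_j\}$, and $B_j$ annihilates such functions. This support is preserved by $B_l$ for $l\ne j$, and by translations to the right in $x_1$. So only terms with \emph{distinct} labels $j$ survive in the Dyson series of $e^{-s'D}$ and in the Neumann series of $(D-iz)^{-1}$. The latter is finite. Term by term, it is $(\hbar\nu)^{-1/2}$ times the Wick quantization of the Neumann series of $f_2=(L-iz)^{-1}u$. This proves the first identity, and the second follows from $a=1-\int\bar uf_2$. The bound on $\partial_1$ holds because $\|D\Phi\|$ is conserved. The bound on $x_1$ follows from $i[H_\nu,x_1]=-2i\partial_1$.
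\end{proof}

\subsection{Proof of Theorem \ref{T:dunkl}}\label{S:dunkl}
Write $H=H_\nu$ and $\delta_{ij}=\delta(x_i-x_j)$. The space $\mathcal D=\bigcap_m\operatorname{dom}H^m$ is invariant under the evolution and under permutations. It is dense in $H^1$, and hence a core for $D$. So it suffices to show that $D\Phi\in\operatorname{dom}H$ and $HD\Phi=DH\Phi$ for $\Phi\in\mathcal D$.

In the sense of distributions,
\[
-\Delta\Phi=H\Phi+2\hbar\sum_{i<j}\delta_{ij}\Phi,\qquad
\Delta B_j\Phi=\operatorname{div}(\mathbf 1_{x_1>x_j}\nabla P_{1j}\Phi)+(\partial_1-\partial_j)(\delta_{1j}\Phi).
\]
Therefore, modulo $H^{-1}$,
\[
\Delta D\Phi=-\hbar\sum_{j>1}(\partial_1+\partial_j)(\delta_{1j}\Phi)-2\hbar\sum_{1<i<j}\partial_1(\delta_{ij}\Phi).
\]
Each term is a tangential derivative of an $H^{1/2}$ trace, so it belongs to $H^{-1}(\R^\nu)$. Thus $D\Phi\in H^1$.

Subspaces of codimension two have zero $H^1$ capacity. It therefore suffices to check the equation away from the intersections of two collision hyperplanes. Off the hyperplanes, $-\Delta D\Phi=DH\Phi$ is clear. Consider a point lying on the single hyperplane $r:=x_i-x_j=0$. Near it, elements of $\mathcal D$ are smooth up to either side, by elliptic regularity for their even (Robin) and odd (Dirichlet) parts. They satisfy the jump conditions
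\[
[\Phi]=0,\qquad[\partial_r\Phi]=-\hbar\Phi,\qquad\partial_r=\tfrac12(\partial_i-\partial_j).
\]
We must verify these conditions for $D\Phi$. They hold for tangential derivatives of $\Phi$. They hold for $B_l\Phi$ if $\{1,l\}\ne\{i,j\}$, because the indicator is then locally constant. Only the case $i=1$ and the function
\[
G=\partial_r\Phi+\hbar\mathbf 1_{r>0}\Phi(-r)
\]
remain. Here $[G]=-\hbar\Phi+\hbar\Phi=0$. Also $[\partial_r^2\Phi]=0$, since $H\Phi$ and the tangential derivatives of $\Phi$ are continuous. Hence $[\partial_rG]=-\hbar\partial_r\Phi(0^-)=-\hbar G(0)$. \qed

\subsection{Proof of Theorem \ref{T:rad}}
We take
\[
\cW=e^{-sD^*}\tau_s,
\]
where $\tau_s$ acts in $x_1$. Then $\|\cW\|\le2$. The $r$-th term of its Dyson series is a sum over fewer than $N^r$ choices of distinct labels $j_1,\dots,j_r$ of expressions
\[
(-\hbar)^r\int_{d_i>0}\mathbf 1(\cdots)\,\Phi\Big(x_1+\sum d_i,\dots,x_{j_i}-d_i,\dots\Big)\,dd_1\cdots dd_r,
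\]
where $\mathbf 1(\cdots)$ is an indicator function. Compression to $\Delta$ forces $\sum d_i<|\Delta|$. So $\cW$ is Volterra.

The proof moves the first particle far to the right at time zero, lets it evolve there, and brings it back at time $t$.

\subsubsection{Time zero}
We claim that for $s'\ge0$,
\begin{equation}\label{semi}
\|e^{-s'D}I-Ie^{-s'L^0}\|^2\lesssim\hbar(1+s')e^{\hbar s'}.
\end{equation}
The expectation of $B_j$ in the state $\phi_0(x_j)$ is the operator $L^0-\partial$ in the variable $x_1$. Since the labels are distinct, the $r$-th Dyson term of $I^*e^{-s'D}I$ is that of $e^{-s'L^0}$ multiplied by $\prod_{i=1}^r(1-i\hbar)_+=1+O(\hbar r^2)$. As in Lemma \ref{L:W}, the classical term has norm at most $\|\phi_0\|_{L^1}^{2r}/(2r)!$. Therefore
\begin{equation}\label{mean}
\|I^*e^{-s'D}I-e^{-s'L^0}\|\lesssim\hbar\qquad\text{uniformly in }s'.
\end{equation}
Let $\|h\|=1$. We use \eqref{DD}, the inequality $\|S\Phi\|\ge|\la\phi_0,I^*\Phi\ra|$, and \eqref{mean}. They give
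\begin{align*}
\|e^{-s'D}Ih\|^2&\le1-\int_0^{s'}|\la\phi_0,e^{-s''L^0}h\ra|^2ds''+C\hbar s'e^{\hbar s'}\\
&=\|e^{-s'L^0}h\|^2+C\hbar s'e^{\hbar s'}.
\end{align*}
Now expand the square of $\|e^{-s'D}Ih-Ie^{-s'L^0}h\|$ and use \eqref{mean} for the cross term. This proves \eqref{semi}.

The Laplace transform of \eqref{semi} gives $\|(D-iz_j)^{-1}I\phi_0-Im_j^{+,0}\|\lesssim\hbar^{1/2}$. With Theorem \ref{T:dunkl} and \eqref{res}, this proves \eqref{rad2}.

\subsubsection{A distant particle evolves freely}
Let $\Lambda=N^{1/32}$, and let $p^\flat$ be a smooth cutoff of $\chi_{>-s/4}p$ to frequencies $\lesssim\Lambda$. Then $\|p-p^\flat\|$ is bounded by the right side of \eqref{rad1}. So it suffices to treat $p^\flat$. Let $\|p\|=1$. For $t'$ between $0$ and $t$, put $p_{t'}=\tau_se^{i(t'-t)\partial^2}p^\flat$. Since $\Lambda|t|\le N^{-1/3}s$, nonstationary phase gives $\|\chi_{<s/2}p_{t'}\|\lesssim N^{-10}$.

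By Lemma \ref{L:W}, $W_+^0e^{-it\partial^2}p^\flat=e^{-s(L^0)^*}W_+^0p_0$. By \eqref{cook}, $W_+^0p_0=p_0+O(N^{-10})$. The mirror image of \eqref{semi} and Theorem \ref{T:dunkl} then give
\begin{equation}\label{moved}
e^{-itH_N}IW_+^0e^{-it\partial^2}p^\flat=e^{-sD^*}\Phi(t)+O(N^{-1/32}),\qquad\Phi(t')=e^{-it'H_N}Ip_0 .
\end{equation}
We compare $\Phi(t')$ with $p_{t'}\otimes\Psi'(t')$. Both belong to the form domain, and their equations differ only by the interactions of the first particle. Hence
\[
\Big|\frac d{dt'}\la\Phi(t'),p_{t'}\otimes\Psi'(t')\ra\Big|\le2\big\|\Phi(t')|_{x_1=x_2}\big\|\,\big\|p_{t'}(x_2)\Psi'(t',x_2,\dots,x_N)\big\|.
\]
The trace is at most $(\|\Phi\|\|\partial_1\Phi\|)^{1/2}\lesssim\Lambda^{1/2}$, by Corollary \ref{C:dunkl}. To estimate the last factor, split at $x_2=s/2$. By \eqref{virial} and Sobolev embedding in $x_2$, it is
\[
O\big(\|p_{t'}\|_{L^\infty}(1+|t|)/s+N^{-10}\big).
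\]
The $L^4_tL^\infty_x$ Strichartz estimate for the free evolution now gives
\[
\|\Phi(t)-\tau_sp^\flat\otimes\Psi'\|^2\lesssim\Lambda^{1/2}(1+|t|)^{7/4}s^{-1}\lesssim N^{-3/64+2\ve}.
\]
Together with \eqref{moved}, this proves \eqref{rad1}.

\subsubsection{Exponentials}
Let $z=z_j$ and $J(x)=e^{izx}\Op(g_2(x,z))\Psi'$. We have
\[
g_2'=ug_1,\qquad g_1(x)=\int_x^\infty e^{iz(x'-x)}\bar u(x')g_2(x')\,dx'.
\]
Also $\bu(x)$ commutes with $\Op(g_2(x'))$ for $x<x'$. Therefore
\[
J'(x)=izJ(x)+\int_x^\infty\bu^*(x')\bu(x)J(x')\,dx',
\]
which is the equation $D^*J=-izJ$. Cut $J$ off smoothly to the left of $y$. The resulting error in this equation is supported in $x\le y$, and $e^{-s'D^*}$ moves supports to the left. So Duhamel's formula gives
\[
\chi_{>y}J=e^{-izs}\chi_{>y}e^{-sD^*}\chi_{>y+s}J .
\]
If $J$ is replaced by $e^{izx}\otimes\Psi'$ on the right, we obtain $\chi_{>y}\cW(e^{izx}\otimes\Psi')$. To estimate the difference, note that
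\[
1-\Op(g_2(x))=\int_x^\infty\Op(g_1(x'))\bu(x')\,dx'.
\]
The mirror image of \eqref{res} gives $\int\|\Op(g_1(x'))^*\Phi\|^2dx'\lesssim\|\Phi\|^2$. Thus, for $x>y+s$,
\[
\|(1-\Op(g_2(x)))\Psi'\|\lesssim\|\chi_{>x}\Psi'\|\lesssim(1+|t|)/s\lesssim N^{-1/3}.
\]
This proves \eqref{rad3}. \qed

\section{Proof of the Soliton Estimates (Theorems \ref{T:meas} and \ref{T:sol})}\label{S:sol}

\subsection{Proof of Theorem \ref{T:meas}}
The $Y_l$ commute with the evolution by Corollary \ref{C:dunkl}. By \eqref{prod}, $\|[Y_l,\Op(G)]\|\lesssim\hbar|G|$. Writing $\eta$ as a Fourier integral gives \eqref{comm}, since $\hbar/\sigma=N^{-1/2+2\ve}$.

We use two more classical identities \cite[Part I, Chapter III]{FT}. The gradients of $a$ are $\partial_{\bar u}a=-f_2g_2$ and $\partial_ua=-f_1g_1$. Moreover, $a(z)$ Poisson commutes with $a(w)$ and with $\overline{a(w)}$. By Lemma \ref{L:wick}, the latter fact gives
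\[
\|[Y_l,Y_m]\|\lesssim\hbar^2 .
\]
So the factors of $\Pi_{\alpha'}$ can be reordered at a cost $O(\hbar^2/\sigma^2)=O(N^{-1+4\ve})$. Moving the $l$-th factor to the left, we get
\[
\|(Y_l-\alpha'_{(l)})\Phi\|\le\sigma\|\Phi\|+CN^{-1+4\ve}.
\]
By \eqref{lln} and \eqref{comm}, $\|(A'(z_j)-a_j')\Phi\|\lesssim N^{-1/2+2\ve}$. Now \eqref{sharp} follows from $A'(\zeta)=A'(z_j)+O(|\alpha|)$ and
\[
A(\zeta)=-a_j'(Y_{2j-1}+iY_{2j}-\alpha_j)+\alpha_j(A'(z_j)-a_j')+O(|\alpha|^2).
\]

For \eqref{clt}, reorder $\Pi_{\alpha'}^*\Pi_{\alpha'}$ as $\prod_l\eta((Y_l-\alpha'_{(l)})/\sigma)^2$, and write each factor as a Fourier integral. For $\theta\in\R^{2n}$,
\[
\prod_le^{i\theta_lY_l/\sigma}=e^{i\theta\cdot Y/\sigma}+O(|\theta|^2\hbar^2/\sigma^2).
\]
The symbol of $\theta\cdot Y$ vanishes at $\phi_0$, and its $\bar u$-gradient there is $r_\theta$. By Lemma \ref{L:clt} and \eqref{cov},
\[
\la\phi_0^{\otimes\nu},e^{i\theta\cdot Y/\sigma}\phi_0^{\otimes\nu}\ra=\E\,e^{i\theta\cdot\xi/(\sigma\sqrt N)}+O\big(N^{-1/2+6\ve}(1+|\theta|)^3\big).
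\]
Integration in $\theta$ gives \eqref{clt}. \qed

\subsection{Proof of Theorem \ref{T:sol}}

\subsubsection{The time part of the Lax pair}
The Heisenberg derivative of a family $O_t$ is the operator $\dot O_t$ defined by $\frac d{dt}(e^{itH}O_te^{-itH})=e^{itH}\dot O_te^{-itH}$. Here $H=H_\nu$ on each $\hh_\nu$. The next lemma says that the time part of the Lax pair has no quantum correction.

\begin{lemma}\label{L:heis}
Let $w\in C_c^\infty(\R)$ and $\im z>\hbar/2$. Let $\psi$ be either $f(x,z)$ or $e^{izx-iz^2t}g(x,z)$. The Heisenberg derivatives of $\Op(\int w\psi_1)$ and $\Op(\int w\psi_2)$ are the quantizations of
\[
-i\int\bar u\big((w'+2izw)\psi_2+2wu\psi_1\big)\qquad\text{and}\qquad i\int(w''+2|u|^2w)\psi_2 .
\]
\end{lemma}

\begin{proof}
Let $\Phi(t)\in\hh_\nu\cap\operatorname{dom}H_\nu$ solve the Schr\"odinger equation. By \eqref{res} and Theorem \ref{T:dunkl}, so does $M(t,x)=\Op(f_2(x))\Phi(t)$, and $M(t)\in H^1(\R^\nu)$.

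Test this equation against $\bar w\otimes\Xi(t)$, where $\Xi$ is a symmetric solution with $\nu-1$ particles. We get
\[
\frac d{dt}\int w\la\Xi,M(x)\ra dx=i\int w''\la\Xi,M(x)\ra dx+2i\int w\la\bu(x)\Xi,\bu(x)M(x)\ra dx .
\]
Since $M\in H^1$, the trace $\bu(x)M(x)$ is the limit of $\bu(x')M(x)$ as $x'\downarrow x$. For $x'>x$, the operator $\bu(x')$ commutes with $\Op(f_2(x))$. So the last term is Wick ordered, and the formula for $f_2$ follows.

Next, $\int wf_1=\int w-\int\tilde w\bar uf_2$, where $\tilde w(x)=\int_x^\infty w$. For a symmetric solution $\Xi$ with $\nu$ particles, the continuity equation gives
\[
\frac d{dt}\la\Xi,\tilde w(x_1)M\ra=i\la\Xi,(w'+2w\partial_1)M\ra .
\]
Together with $f_2'=izf_2+uf_1$, this is the formula for $f_1$.

By reflection and adjoints, the derivatives for $g_1$ and $g_2$ are the quantized weak forms of $-i(g_1''+2|u|^2g_1)$ and $-i(ug_1'-u'g_1)$. Substituting $g_1'=-izg_1-\bar ug_2$ and $g_2'=ug_1$ gives the stated formulas for $e^{izx-iz^2t}g$.
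\end{proof}

\subsubsection{An adiabatic invariant}
Let $\zeta$ lie in a fixed small neighborhood of $z_j$. Let $y_0\in\R$ and $y_t=y_0+2t\re\zeta$. Consider the matrix of symbols with columns
\[
F_t(x)=\big(f(x,\zeta),\ e^{i\zeta(x-y_0)-i\zeta^2t}g(x,\zeta)\big).
\]
The exponential has modulus one at $x=y_t$. The operator $\Op(F_t(x))$ acts on $\hh_N\oplus\hh_{N-1}$. Classically, $F_t$ has rank one when $a(\zeta)=0$, and its kernel encodes the norming constant. We show that the approximate kernel moves at a rate controlled by conserved operators.

\begin{lemma}\label{L:adia}
Let $v\in\hh_N\oplus\hh_{N-1}$ and $v_t=e^{-itH}v$. Uniformly in $y_0$ and $t\in\R$,
\begin{multline*}
\|\Op(F_t(y_t))v_t\|^2\lesssim\|\Op(F_0(y_0))v\|^2\\
+(1+|t|)\big(\|v\|\|A(\zeta)v\|+\|(A'(\zeta)-a_j')v\|^2+\hbar\|v\|^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
All symbols in this proof have uniformly bounded norms. Fix $0\le w\in C_c^\infty(0,\ell_0)$ with $\int w=1$, and put
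\[
X=\int w(x-y_t)F_t(x)\,dx .
\]
Let $T(x,y)$ be the transfer matrix of \eqref{ZS}. Then $X=\tilde TF_t(y_t)$, where $\tilde T=\int w(x-y_t)T(x,y_t)dx$. By Lemma \ref{L:jost}, we can fix $\ell_0$ so small that $\tilde T$ is invertible in the algebra of matrix symbols. This has three consequences.
\begin{enumerate}
\item By Lemma \ref{L:heis}, the Heisenberg derivative of $\Op(X)$ is $\Op(VX)$ for a matrix symbol $V$.
\item The symbol $\det X$ is a multiple of $a=a(\zeta)$.
\item Differentiating $a=f_1g_2-f_2g_1$ in $\zeta$ gives $a'(\zeta)=\sum_{i,l}G_{il}X_{il}$ for some symbols $G_{il}$.
\end{enumerate}
Put $\tilde a=a'(\zeta)-a_j'$. On $\hh_N$ and on $\hh_{N-1}$ define
\[
\Theta=\sum_{i,l}\Op(X_{il})^*\Op(X_{il})+\Op(\tilde a)^*\Op(\tilde a).
\]
By (3), $\sum G_{il}X_{il}-\tilde a$ is the nonzero constant $a_j'$. With \eqref{prod} this gives $C^{-1}\le\Theta\le C$. Hence $\Theta^{-1}$ commutes with each quantized symbol up to $O(\hbar)$.

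Set $Q(t)=\la\Op(X)v_t,\Theta^{-1}\Op(X)v_t\ra$. Up to an error $O(\hbar\|v\|^2)$, it is comparable to $\|\Op(F_t(y_t))v_t\|^2$. The operator $\Op(\tilde a)$ is conserved. With $\Sigma=V+V^*$, (1) and \eqref{prod} give
\[
Q'(t)=\big\la v_t,\Theta^{-2}\Op\big(|\tilde a|^2X^*\Sigma X+\Gamma\big)v_t\big\ra+O(\hbar\|v\|^2),
\]
where $|\tilde a|^2$ is the product of $\tilde a$ and its conjugate, and
\[
\Gamma=\tr(X^*X)X^*\Sigma X-\tr(X^*\Sigma X)X^*X .
\]
The entries of $\Gamma$ are
\[
\Gamma_{pq}=\sum_{i,k,l,m}\Sigma_{kl}\big(\bar X_{im}\bar X_{kp}\,X_{im}X_{lq}-\bar X_{ip}\bar X_{km}\,X_{iq}X_{lm}\big).
\]
Each minor $X_{im}X_{lq}-X_{iq}X_{lm}$ equals $0$ or $\pm\det X$. By (2), $\Gamma=\Gamma_1a+\bar a\Gamma_2$ for matrix symbols $\Gamma_1,\Gamma_2$. Using \eqref{prod}, move $a$ and $\tilde a$ to the right and their conjugates to the left. This gives
\[
|Q'(t)|\lesssim\|v_t\|\|A(\zeta)v_t\|+\|\Op(\tilde a)v_t\|^2+\hbar\|v_t\|^2 .
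\]
The right side is independent of $t$, and the lemma follows.
\end{proof}

\subsubsection{End of the proof}
We use an elementary fact. Let $\mu=ce^{iz_jy}$ and $\mathsf x=\kappa_j^{-1}\log|c|$. Let $\tilde\mu=\mu e^\vartheta$, where $|\vartheta|\le\epsilon(1+|y-\mathsf x|)$ and $\epsilon$ is small. Then
\[
\frac{|\mu-\tilde\mu|}{(1+|\mu|)(1+|\tilde\mu|)}\le|\vartheta|e^{2|\vartheta|-\kappa_j|y-\mathsf x|}\lesssim\epsilon .
\]
So the lines through $(1,-\mu)$ and $(1,-\tilde\mu)$ make an angle $O(\epsilon)$. Hence, for bounded vectors $P_1,P_2$,
\begin{equation}\label{chord}
\frac{\|P_1-\mu P_2\|}{1+|\mu|}\lesssim\frac{\|P_1-\tilde\mu P_2\|}{1+|\tilde\mu|}+\epsilon,
\end{equation}
and the same holds with $\mu$ and $\tilde\mu$ exchanged.

Given $y$, we apply Lemma \ref{L:adia} with
\[
\zeta=z_j+\alpha_j,\quad y_0=y-2t\re\zeta,\quad\mu_0=c_j^0e^{i\zeta y_0},\quad v=\big(\Pi\phi_0^{\otimes N},-\mu_0\Pi\phi_0^{\otimes(N-1)}\big).
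\]
For $u=\phi_0$ we have $f(y_0,z_j)=c_j^0e^{iz_jy_0}g(y_0,z_j)$. Moving $z_j$ to $\zeta$ changes $f$ and $g$ by $O(|\alpha|)$. So \eqref{chord}, \eqref{lln} and \eqref{comm} give
\[
\|\Op(F_0(y_0))v\|\lesssim(1+|\mu_0|)N^{-1/2+C\ve}.
\]
Put $\tilde\mu=c_j^0e^{i\zeta y-i\zeta^2t}$, so that $|\tilde\mu|=|\mu_0|$. We have $\sigma|t|\le N^{-\ve}$. By Lemma \ref{L:adia}, \eqref{clt} and \eqref{sharp},
\begin{equation}\label{point}
\|\Op(f(y,\zeta))\Pi\Psi-\tilde\mu\Op(g(y,\zeta))\Pi\Psi'\|\lesssim(1+|\tilde\mu|)\big(N^{-\ve/2}\rho+N^{-1/4+C\ve}\big).
\end{equation}
Let $\mu=c_je^{iz_jy}$, where $c_j=c_j^0e^{\omega_j-iz_j^2t}$. The choice $\omega_j=2\kappa_jt\alpha_j$ gives exactly
\[
\tilde\mu=\mu\exp\big(i\alpha_j(y-2t\re z_j)-i\alpha_j^2t\big),\qquad|\mathsf x_j-2t\re z_j|\lesssim N^{2\ve}.
\]
Thus \eqref{chord} applies with $\epsilon\lesssim N^{-1/2+3\ve}$, and \eqref{point} holds with $(z_j,\mu)$ in place of $(\zeta,\tilde\mu)$.

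Finally we pass from this pointwise bound to an $L^2$ bound. Let $F(x)=(f(x,z_j),e^{iz_j(x-y)}g(x,z_j))$, and let $F^{(2)}$ be its second row. These symbols are uniformly bounded for $x\ge y$. By \eqref{diss},
\[
F(R)^*F(R)+2\kappa_j\int_y^RF^{(2)}(x)^*F^{(2)}(x)\,dx=F(y)^*F(y).
\]
Quantize this identity and take the expectation in $\tilde v=(\Pi\Psi,-\mu\Pi\Psi')$. By \eqref{prod},
\[
2\kappa_j\int_y^R\|\Op(F^{(2)}(x))\tilde v\|^2dx\le\|\Op(F(y))\tilde v\|^2+C\hbar R(1+|\mu|)^2 .
\]
The first term on the right has just been estimated, and $\hbar R=N^{-1/4}$. By \eqref{comm}, $\Op(F^{(2)}(\cdot))\tilde v$ differs from $\Pi Z_j$ by $O((1+|\mu|)N^{-1/8+2\ve})$ in $L^2(y,R)$. Theorem \ref{T:sol} follows. \qed

\section{Proof of Optimality (Theorem \ref{T:opt})}\label{S:opt}

By Theorem \ref{T:main}, we may replace $\gamma_N^{(1)}(t)$ by $\bar\gamma=\E|\phi^\omega(t)\ra\la\phi^\omega(t)|$. What remains is a question about NLS. We first control the dependence on $\omega$ uniformly in time.

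\begin{lemma}\label{L:comp}
Let $u$ and $\tilde u$ be generic, of norm at most one, with the same $a$ and $b$ and with $\tilde c_j=e^{\omega_j}c_j$. Then
\begin{equation}\label{diff}
\tilde u-u=\sum_j\Big(\frac{1-e^{-\omega_j}}{ia_j'}\,\tilde m_j^+\,g_2(\cdot,z_j)+\frac{1-e^{\bar\omega_j}}{\overline{ia_j'}}\,\tilde m_j^-\,\overline{f_1(\cdot,z_j)}\Big).
\end{equation}
With constants depending only on $a$, and also on $\omega$ where indicated,
\begin{gather}
\min(1,|\re\omega_1|)\lesssim\inf_{\theta\in\R}\|\tilde u-e^{i\theta}u\|,\qquad\|\tilde u-u\|\lesssim|\omega|,\label{lip}\\
|\tilde u(x)-u(x)|\le C_\omega\sum_je^{-\kappa_j|x-\mathsf x_j|}.\label{loc}
\end{gather}
If $b=0$, then also $|u(x)|\lesssim\sum_je^{-\kappa_j|x-\mathsf x_j|}$.
\end{lemma}

\begin{proof}
Let $U$ be the unitary of Lemma \ref{L:U} which takes $u$ to $\tilde u$. If $h$ is supported in $(-\infty,y]$, Lemma \ref{L:dec} gives
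\[
Uh=\tilde W_+q+\sum_j\lambda_j(1-e^{-\omega_j})\tilde m_j^+,
\]
and the first term vanishes for $x>y$. So in the region $x>x'$ the kernel of $U$ is
\[
\sum_j\frac{1-e^{-\omega_j}}{ia_j'}\,\tilde m_j^+(x)\overline{m_j^-(x')}.
\]
In the region $x<x'$ it is the mirror image of this expression. The same formula and the Volterra property show that $\|\chi_\Delta(U-1)\chi_\Delta\|\to0$ uniformly as $|\Delta|\to0$. Hence $U-1$ is the integral operator with this kernel. Apply it to $u$, and use $\int_{-\infty}^xg_1u=g_2$ and $\int_x^\infty\bar f_2u=\bar f_1$ at $z=z_j$. This gives \eqref{diff}.

The upper bound in \eqref{lip} follows from \eqref{eig} when $|\omega|\le1$, and it is trivial otherwise. At $z=z_j$ we have $|f|\le\min(1,e^{\kappa_j(\mathsf x_j-x)})$ and $|g|\le\min(1,e^{\kappa_j(x-\mathsf x_j)})$, which gives \eqref{loc}. If $b=0$, the choice $\omega_j=i\pi$ for all $j$ gives $\tilde u=-u$, and the last claim follows from \eqref{loc}.

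For the lower bound, evaluate the Jost functions at $(\mathsf x_1,z_1)$. Then $|f|=|g|$ and $|\tilde f|=e^{\re\omega_1}|\tilde g|$. Differentiating $a=\tilde f_1\tilde g_2-\tilde f_2\tilde g_1$ in $z$ gives $|\tilde f|+|\tilde g|\gtrsim|a_1'|$. Hence $\big||\tilde f|-|\tilde g|\big|\gtrsim\min(1,|\re\omega_1|)$. By Lemma \ref{L:jost}, $|f|$ and $|g|$ are uniformly Lipschitz functions of $u$ on the unit ball of $L^2$. They are also invariant under $u\mapsto e^{i\theta}u$. The lower bound follows.
\end{proof}

Each $\re\xi_j$ has positive variance. Indeed, the boost $e^{ivx}\phi_0$ preserves the mass and moves $z_j$ to $z_j+v$, while a constant phase does not move $z_j$. So the gradient of $\re z_j$ is not a complex multiple of $\phi_0$.

Let $\tilde\xi$ be an independent copy of $\xi$, and let $u=\phi^\omega(t)$ and $\tilde u=\phi^{\tilde\omega}(t)$ be the corresponding functions.

\subsection{The Threshold}
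By \eqref{lip},
\[
1-\la\phi(t),\bar\gamma\phi(t)\ra\le\E\|u-\phi(t)\|^2\lesssim t^2/N .
\]
In the other direction,
\[
2(1-\|\bar\gamma\|_{\rm op})\ge1-\Tr\bar\gamma^2=\E\big(1-|\la u,\tilde u\ra|^2\big)\gtrsim\E\min\big(1,|\re(\omega_1-\tilde\omega_1)|^2\big).
\]
The right side is at least $C^{-1}\min(1,t^2/N)$. This proves (a).

\subsection{The Remaining Condensate}
We use the soliton resolution theorem of Borghese, Jenkins and McLaughlin \cite[Theorem 1.1]{BJM} in the following form. Take a generic solution of NLS and a velocity $v$. As $t\to\infty$, its difference from a solution $S_v$ with $b=0$ tends to zero, uniformly on bounded sets of $x-vt$. The eigenvalues of $S_v$ are the $z_j$ with $2\re z_j=v$. Its norming constants are the original ones multiplied by nonzero factors which depend only on $a$, $|b|$ and $v$. (In \cite{BJM} these factors depend continuously on $x/t$, which here tends to $v$.)

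Fix $T$ and let $t=T\sqrt N$. Then $\omega$ and $\tilde\omega$ do not depend on $N$. Let $S_v$ and $\tilde S_v$ correspond to $\phi^\omega$ and $\phi^{\tilde\omega}$. By \eqref{loc}, $\tilde u-u$ and $\tilde S_v-S_v$ are exponentially localized around the rays $x=2t\re z_j$. Hence, as $N\to\infty$,
\[
\la u,\tilde u-u\ra=\sum_v\la S_v,\tilde S_v-S_v\ra+o(1).
\]
By \eqref{mass}, $\sum_v\|S_v\|^2=2\sum_j\kappa_j$. The position parameters of $S_v$ are $vt+2T\re\xi_j+O(1)$. So the last statement of Lemma \ref{L:comp} gives
\[
|\la S_v,\tilde S_v\ra|\lesssim\sum_{j,l}e^{-cT|\re(\xi_j-\tilde\xi_l)|}.
\]
With $m=1-2\sum\kappa_j$, dominated convergence yields
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\E|\la u,\tilde u\ra-m|=0 .
\]
Since $\bar\gamma\ge|\E u\ra\la\E u|$, we have
\[
\E\la u,\tilde u\ra=\|\E u\|^2\le\|\bar\gamma\|_{\rm op}\le(\Tr\bar\gamma^2)^{1/2}=\big(\E|\la u,\tilde u\ra|^2\big)^{1/2}.
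\]
This proves (b). \qed

\appendix
\section{Basic Facts on Wick Quantization}\label{A:wick}

A \emph{symbol} of charge $e$ is a series
\[
G(u)=\sum_{p-q=e}\la u^{\otimes q},G_pu^{\otimes p}\ra,\qquad|G|:=\sum_{p-q=e}100^{p+q}\|G_p\|<\infty,
\]
with bounded operators $G_p:\hh_p\to\hh_q$. The values of $G$ on Schwartz functions determine the $G_p$. We have $|FG|\le|F||G|$ and $\Op(\bar G)=\Op(G)^*$. The operator $\Op(G)$ maps $\hh_\nu$ to $\hh_{\nu-e}$. In this paper $|e|$ and $|\nu-N|$ are bounded by absolute constants. Our matrix symbols have charge $0$ on the diagonal, $1$ below it and $-1$ above it.

\begin{lemma}\label{L:wick}
The bounds \eqref{prod} hold, and
\[
\Op(F)\Op(G)=\Op(FG)+\hbar\Op\Big(\int\partial_{u(x)}F\,\partial_{\bar u(x)}G\,dx\Big)+O(\hbar^2|F||G|).
\]
Moreover,
\begin{equation}\label{lln}
\|\Op(G)\phi_0^{\otimes\nu}-G(\phi_0)\phi_0^{\otimes(\nu-e)}\|\lesssim\hbar^{1/2}|G|.
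\end{equation}
\end{lemma}

\begin{proof}
On $\hh_\nu$, the quantization of one term is the symmetrization of $G_p\otimes1$ multiplied by
\[
\hbar^{(p+q)/2}\frac{\sqrt{\nu!\,(\nu-e)!}}{(\nu-p)!}.
\]
It vanishes for $p>\nu$, and its norm is at most $2^{p+q}\|G_p\|$.

Consider two terms of degrees $(p,q)$ and $(p',q')$ whose kernels have norm one. By Wick's theorem (see \cite{AN}), the product of their quantizations is a sum over $r$-fold contractions. These have coefficients $\hbar^rr!\binom pr\binom{q'}r\le(\hbar p)^r\binom{q'}r$ and kernels of norm at most one. If $p>2N$, all the operators in the statement vanish. Otherwise the contractions with $r\ge m$ contribute at most $(\hbar p)^m3^{q'}2^{p+q+p'+q'}$. Summation with $m=1,2$ proves the product formulas.

The explicit coefficient above gives $\la\phi_0^{\otimes(\nu-e)},\Op(G)\phi_0^{\otimes\nu}\ra=G(\phi_0)+O(\hbar|G|)$. Apply this to $G$ and to $\bar GG$, and expand the square in \eqref{lln}.
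\end{proof}

\begin{lemma}\label{L:jost}
The entries of $f(x,z)$ and $g(x,z)$, the function $a(z)$, and their $z$-derivatives are symbols. Their norms are bounded uniformly in $x$ and locally uniformly in $\im z>0$. The entries of the transfer matrix satisfy $|T(x,y)-1|\lesssim(x-y)^{1/2}$ for $0\le x-y\le1$. Integrating any of these in $x$ against $w$, $wu$, $w\bar u$ or $w|u|^2$, with $w\in C_c^\infty$, again gives bounded symbols. All of this remains true if $100$ is replaced by any larger number.
\end{lemma}

\begin{proof}
Let $\kappa=\im z$. The $r$-th term of \eqref{series} is given by an operator from $L^2(y_1<\dots<y_r)$ to $L^2(y_1'<\dots<y_r')$. Its kernel is bounded by $\prod\mathbf 1_{y_i<y_i'}e^{-\kappa(y_i'-y_i)}$, so its norm is at most $\kappa^{-r}$. Restricting a symmetric function to a simplex divides its norm by $\sqrt{r!}$. Thus $\|G_r\|\le\kappa^{-r}/r!$. The same argument applies to $f_1$ and $a$.

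Integration against $wu$ or $w\bar u$ multiplies the supremum over $x$ of each kernel norm by at most $\|w\|_{L^2}$. For $w|u|^2$ the factor is $\|w\|_{L^\infty}$, and for $w$ it is $\|w\|_{L^1}$. This also covers $f_2=\int_{-\infty}^xe^{iz(x-y)}uf_1\,dy$ and $g_1$. Cauchy's formula handles the $z$-derivatives.

The term of degree $r\geq1$ in $T(x,y)$ has a kernel bounded by one on a simplex of volume $(x-y)^r/r!$. We bound it by its Hilbert--Schmidt norm. The term of degree zero is $\operatorname{diag}(1,e^{iz(x-y)})$.
\end{proof}

The last lemma is an operator version of Hoeffding's central limit theorem for $U$-statistics \cite{Hoe}.

\begin{lemma}\label{L:clt}
Let $G$ be a real symbol of charge zero with $G(\phi_0)=0$ and $\sum200^{2p}\|G_p\|\lesssim1$. Let $r$ be the component of $\partial_{\bar u}G(\phi_0)$ orthogonal to $\phi_0$. Then, for $\lambda\in\R$,
\[
\big|\la\phi_0^{\otimes\nu},e^{i\lambda\Op(G)}\phi_0^{\otimes\nu}\ra-e^{-\hbar\lambda^2\|r\|^2/2}\big|\lesssim\hbar^{1/2}(1+\hbar^{1/2}|\lambda|)^3 .
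\]
\end{lemma}

\begin{proof}
Write $Y=\Op(G)$, $\Phi=\phi_0^{\otimes\nu}$ and $\mathsf b=\Op(\la r,u\ra\la u,\phi_0\ra)$. Then $\mathsf b\Phi=0$. Decompose $G_p\phi_0^{\otimes p}$ according to the number $m$ of factors orthogonal to $\phi_0$. Tensoring with $\phi_0^{\otimes(\nu-p)}$ and symmetrizing multiplies the squared norm of the $m$-th component by $\binom pm/\binom\nu m\le(p/\nu)^m$. So the components with $m\ge2$ contribute $O(\hbar)$ to $Y\Phi$. Those with $m=0$ and $m=1$ contribute $G(\phi_0)\Phi$ and $\mathsf b^*\Phi$, up to $O(\hbar)$. Thus $Y\Phi=\mathsf b^*\Phi+O(\hbar)$.

By Lemma \ref{L:wick}, $[Y,\mathsf b^*]=\hbar\Op(P)+O(\hbar^2)$, where $|P|\lesssim1$ and $P(\phi_0)=\|r\|^2$. Let $c(\lambda)=\la\Phi,e^{i\lambda Y}\Phi\ra$. Then
\begin{align*}
c'(\lambda)&=-\int_0^\lambda\la\Phi,e^{i(\lambda-\lambda')Y}[Y,\mathsf b^*]e^{i\lambda'Y}\Phi\ra\,d\lambda'+O(\hbar)\\
&=-\hbar\lambda\|r\|^2c(\lambda)+O(\hbar+\hbar^{3/2}|\lambda|+\hbar^2\lambda^2).
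\end{align*}
In the second line we used $\|[\Op(P),e^{i\lambda'Y}]\|\lesssim\hbar|\lambda'|$ and \eqref{lln}. Integrating this equation proves the lemma.
\end{proof}

\section{Deducing Corollary \ref{C:smooth} from Theorems \ref{T:main} and \ref{T:opt}}\label{A:smooth}

Let $V_N=N^\beta V(N^\beta\cdot)$, and let $\Psi^V(t)$ be the evolution of $\phi_0^{\otimes N}$ with the pair interaction $V_N/N$. As in \cite{CH}, the inequality $\|h\|_{L^\infty}^2\le\|h\|\|h'\|$ and conservation of energy give $\|\partial_1\Psi^V(t)\|\lesssim1$ for all $t$. The same bound holds for $\Psi(t)$. Hence
\[
r\longmapsto\int(\overline{\Psi^V}\Psi)(t,x_2+r,x_2,\dots,x_N)\,dx_2\cdots dx_N
\]
is H\"older continuous of order $1/2$, uniformly in $t$ and $N$. Since $\int V=-2$,
\[
\Big|\frac d{dt}\la\Psi^V,\Psi\ra\Big|\le N\big|\la\Psi^V,(V_N+2\delta)(x_1-x_2)\Psi\ra\big|\lesssim N^{1-\beta/2}.
\]
Therefore $\|\Psi^V(t)-\Psi(t)\|^2\lesssim|t|N^{1-\beta/2}$. If $\beta>3$ and $\ve_0\le(\beta-3)/6$, this is $O(N^{-2\ve_0})$ for $|t|\le N^{1/2+\ve_0}$. The marginals of the two states then differ by $O(N^{-\ve_0})$ in trace norm. \qed

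\end{document}
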